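# On Coding for Subquadratic Token Dissemination in Dynamic Networks

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a coding scheme that delivers $k\le n$ tokens to all $n$ nodes of a dynamic network in $O(nk^{25/26})$ expected rounds. In each round every node broadcasts one packet of $O(\log n)$ bits, and an adversary who has seen these packets then chooses any connected topology. All-to-all dissemination thus takes $O(n^{51/26})$ rounds, and so does counting the nodes. The best earlier bound we know for either problem is $O(n^2/\log n)$. The quadratic barrier can therefore be broken by a polynomial factor, even with packets far too short to carry an encoding vector.

The scheme treats blocks of random linear combinations as jobs in a tandem of virtual queues. Whatever the adversary does, either innovative packets are received at a high rate or some job advances. When a queue fills, its jobs are held by disjoint sets of nodes, and spreading them concurrently repays the time spent moving them.

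## I. Introduction

Most results on network throughput presume that a route, once found, lasts long enough to be used. Kuhn, Lynch, and Oshman [2] introduced a model in which it does not. In each round, each of $n$ nodes broadcasts a packet of $O(\log n)$ bits without knowing who will hear it. An adversary picks the topology, subject only to its being connected. The basic task is *token dissemination*: $k$ tokens of $O(\log n)$ bits, placed arbitrarily, must reach every node. Flooding them one at a time takes $O(nk)$ rounds, which is quadratic in the all-to-all case $k=n$.

Two approaches to improving on flooding have been studied. The first is to forward tokens more cleverly. Against an adversary who sees the packets before choosing the topology, this cannot help much. Dutta, Pandurangan, Rajaraman, Sun, and Viola [5] proved that token forwarding needs $\Omega(nk/\log n)$ rounds; see also [6]. Faster forwarding algorithms are known under further assumptions, such as a well-mixed initial placement [5] or centralized control [5], [7].

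The second approach is coding. Random linear coding finishes in $O(n+k)$ rounds if each packet can carry its encoding vector [4], but that vector has at least $k$ bits. Haeupler and Karger [3] accounted for this overhead and obtained $O(n^2/\log n)$ rounds for $k=n$ with packets of $O(\log n)$ bits. To our knowledge, it has remained open whether any distributed algorithm with such packets runs in $O(n^{2-\varepsilon})$ rounds. This is so even against the weaker adversaries of [5], [7].

We answer this question affirmatively, against the strongest of these adversaries. We use an idea from the analysis of random linear coding by Lun, Médard, Koetter, and Effros [1]: innovation is measured against auxiliary random combinations rather than against the message. Our scheme also resembles that analysis in that innovative information is tracked as jobs in a queueing network, where a job advances only if the upstream side is ahead by a margin. In [1], the queues sit at nodes along fixed paths. Here no path lasts, so our queues are virtual and shared by the whole network. Our jobs are blocks large enough that announcing their movements is cheap.

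Several other ideas have precedents. Moving load down a gradient in a changing network is due to Awerbuch and Leighton [8]. Placing different data at different nodes and then exchanging it appears in [5], [7], and [5] bounds progress by counting classes of nodes. Gathering tokens at one node before coding them is from [3]. The new ingredient is a way to force such a placement with anonymous broadcasts, which the adversary may duplicate or scatter at will.

Section II describes the scheme and Section III states the model formally. Section IV gives the coding theorems and the reasons they hold. The formal arguments are in the Appendix.

## II. Coding scheme

We first suppose that one node has $K$ tokens to send. Section IV-B removes this assumption.

The scheme has an integer parameter $R$, its speedup over flooding. We assume that $R$ exceeds a large absolute constant and that $R^{26}\le n$. Fix primes $p$ and $p'$, and put

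$$K=R^{22},\quad x=R^{13},\quad y=\lceil n/R^{16}\rceil,\quad 2x\le p\le 4x,\quad R^7\le p'\le 2R^7,\quad M=Rp'.$$

### A. Blocks and packets

Tokens are elements of $\mathbb F_q$, where $q>n^6$ is prime and $\log q=O(\log n)$. The message is a vector $w\in\mathbb F_q^K$.

For $B\in\{1,\dots,n\}$, *block* $B$ consists of the $x$ combinations $v_{B,j}=\langle g_{B,j},w\rangle$, $0\le j<x$. The vectors $g_{B,j}$ form a fixed table, supplied by Lemma 1. For $\alpha\in\{1,\dots,n^2\}$, *packet* $(B,\alpha)$ carries the value

$$\sum_{j=0}^{x-1}\alpha^j v_{B,j}.$$

Its header contains only $B$ and $\alpha$. In round $t$ of the scheme, the *fresh* packet of $B$ is $(B,t)$.

Any $x$ distinct packets of $B$ determine the block. A node that has received that many *holds* $B$ and can generate all its packets. The *count* of a node is

$$\sum_B\min\{x,\ \text{number of distinct packets of } B \text{ received}\}.$$

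A node with count at least $2K$ can decode $w$. A *source* is a node that has done so, or the node that had $w$ initially. Sources hold all blocks.

### B. Network-wide operations

An *election* finds the maximum of $O(\log n)$-bit values by flooding the largest value seen for $n$ rounds.

A *test* of a set $Z$ of nodes estimates its size. Each member draws $C\log n$ independent bits, each equal to 1 with probability $1/y$, where $C$ is a large constant. The bitwise OR is flooded for $n$ rounds. The test passes if at least 56% of the resulting bits are 1.

A *sweep* has a prime $P$, a width $\Lambda\le P$, and a duration $T$. It acts on $\Lambda P$ *items*, indexed by $(i,a)\in\{0,\dots,\Lambda-1\}\times\mathbb Z_P$. It runs through the $P^2$ lines

$$\{(i,b+ci):0\le i<\Lambda\},\qquad b,c\in\mathbb Z_P,$$

spending $\lceil T/P^2\rceil$ rounds on each. In each round, a node's *label* is the item with least $i$ that it holds on the current line. The node transmits that item, or is silent if it has no label.

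### C. Queues

The scheme runs in epochs. In each epoch, all nodes keep identical records of queues $1,\dots,R+1$, whose jobs are blocks. Blocks in higher-numbered queues rank higher, with ties broken by block number. A node's *leading block* is the highest-ranked queued block that it holds, if any. Figure 1 gives the scheme.

> **Initialization of an epoch:** Queue $R+1$ contains one previously unused block. The other queues are empty.
>
> **Operation:** Repeat the following *step* until some queue contains $M$ blocks, or until $2R^2M$ steps have been made.
>
> 1. *Merge.* For $Rn$ rounds, each node broadcasts the fresh packet of its current leading block.
> 2. *Find a gap.* List the leading blocks, using at most $R+1$ elections. If there are more than $R$, end the step. Otherwise let $\ell\le R$ be the largest index of a queue containing no leading block. The leading blocks in queues above $\ell$ are the *candidates*. A node is *upstream* if its leading block is a candidate, and *downstream* otherwise. These roles and leading blocks stay fixed for the rest of the step.
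> 3. *Inject.* Run $R^3p$ phases of $Ry$ rounds each. Throughout the phase starting in round $\alpha$, an upstream node with leading block $B$ broadcasts $(B,\alpha)$. A downstream node *adopts* one of the first packets it hears in the phase and repeats it until the phase ends.
> 4. *Spread.* For each candidate $B$ in turn, run a sweep with prime $p$, width $R^3$, and duration $n$. Its items are the packets $(B,\alpha)$ for the $R^3p$ starting rounds $\alpha$ of stage 3. A node holding $B$ holds all these items.
> 5. *Serve.* For each candidate $B$, test the set $Z_B$ of downstream nodes that now hold $B$. If any test passes, move the highest-ranked passing candidate to queue $\ell$. If it came from queue $R+1$, put an unused block there.
>
> **Draining:** If a queue contains $M$ blocks, run a sweep on them with prime $p'$, width $R$, and duration $R^{11}n$. A node transmits a block by broadcasting its fresh packet.
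>
> **Decoding:** At the end of each epoch, nodes with count at least $2K$ become sources. After $81R^{10}$ epochs, the sources flood each of the $K$ tokens for $\lceil n/R\rceil$ rounds.
>
> *Fig. 1. The scheme for a single source.*

The index $\ell$ in stage 2 exists because the block in queue $R+1$ leads at every source. At most $R-1$ leading blocks therefore lie in queues $1,\dots,R$.

## III. Model

The nodes have distinct identifiers of $O(\log n)$ bits. They know an upper bound $n$ on their number and an upper bound $k\le n$ on the number of tokens. The tokens are distinct strings of $O(\log n)$ bits, each initially known to at least one node.

Time proceeds in synchronous rounds. In each round, every node first chooses a packet of $O(\log n)$ bits, possibly using private randomness. The adversary then chooses a connected undirected graph on the nodes. It knows all states, packets, and past random choices, but not future random choices. Finally, every node receives the packets of its neighbors. As is usual in this model, local computation is free.

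Connectivity has a consequence that we use repeatedly. If all informed nodes repeat what they know, the informed set grows by at least one node per round until it contains everyone. Hence elections, and the OR in a test, are computed correctly against every adversary.

## IV. Coding theorems

### A. A single source

Call the reception of a packet of $B$ *innovative* if, at the start of the round, the receiver neither holds $B$ nor has that packet. Simultaneous copies at one receiver count once. Flooding may yield only one useful reception per round, and we aim for order $R$. A step lasts $O(Rn)$ rounds, so we want order $R^2n$ innovative receptions from it.

Suppose that every node transmits the best item it holds under a common ranking, and that $r$ different items are transmitted. Connectivity then forces $r-1$ innovative receptions. So either the merge stage meets our aim, or at most $R$ blocks lead at its end.

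In the latter case there is a gap, which supplies the margin needed to serve a job. Packets leaving the upstream set reach nodes that hold nothing from queue $\ell$ or above. The adversary may scatter these packets so thinly that few nodes complete a block. But then many packets sit at nodes that have few of them, and the spread stage meets our aim. Otherwise, about $y$ downstream nodes complete some candidate, and it moves to queue $\ell$.

A block moves at most $R$ times, so some queue fills within $R^2M$ moves. Because blocks enter a queue only across a gap, the sets of nodes that accepted them are disjoint. These blocks can now spread concurrently. The adversary can prevent this only by giving many of them to each accepting node, which is itself progress. The cost of filling a queue is linear in $M$, while the return is quadratic, and our choice of $M$ makes the return prevail.

We summarize with the following theorem, proved in Appendices A–C.

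**Theorem 1.** *Suppose that one node has $K=R^{22}$ tokens and that $R^{26}\le n$. The scheme of Section II ends within $O(nK/R)$ rounds. Against every adversary, all nodes learn the tokens with probability at least $1-1/n$. No node ever decodes incorrectly.*

### B. Arbitrary placement of tokens

For the general problem, we repeatedly gather $K$ tokens at one node and apply Theorem 1. Gathering uses another sweep. While many tokens remain and no node has $K$ of them, the sweep produces order $R$ new receptions per round. This cannot continue for more than $O(nK/R)$ rounds. Appendix D gives the details.

**Theorem 2.** *There is a distributed algorithm with $O(\log n)$-bit packets that always terminates with all tokens known to all nodes. Against every adversary, it takes $O(nk^{25/26})$ rounds in expectation. If $k\ge\log^7 n$, the same bound holds with probability at least $1-1/n$.*

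Taking the identifiers as tokens gives a counting algorithm, as shown in Appendix E.

**Theorem 3.** *Suppose that there are $\nu$ nodes, which know only a polynomial upper bound on $\nu$. With $O(\log\nu)$-bit packets, they can all determine $\nu$ exactly in $O(\nu^{51/26})$ expected rounds, with error probability $O(1/\nu)$.*

## V. Conclusion

Coding beats token forwarding in dynamic networks by a polynomial factor, even when headers are charged in full and packets have logarithmic length. Innovative information can still be organized as jobs in a tandem of queues when the network has no lasting paths.

We have not determined the optimal exponent, and the only general lower bound we know is linear. The scheme uses randomness, though only in tests and in hashing tokens, and we do not know whether this is necessary. Its coding table is shown to exist by a random choice and may be found by exhaustive search. An explicit table would be of interest.

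## Appendix: Formal arguments for the main results

### A. Decoding

**Lemma 1.** *The table $(g_{B,j})$ can be chosen so that any $2K$ distinct packets, at most $x$ of which come from any one block, determine $w$.*

*Proof.* Choose the $g_{B,j}$ independently and uniformly from $\mathbb F_q^K$, and fix such a set of packets. Their coefficient vectors with respect to the auxiliary combinations $v_{B,j}$ are linearly independent, since those from one block are rows of a Vandermonde matrix. Their coefficient vectors with respect to $w$ are therefore independent and uniform.

A given nonzero vector is orthogonal to all $2K$ of them with probability $q^{-2K}$. There are fewer than $q^K$ nonzero vectors and at most $(n^3)^{2K}$ sets of packets. The probability that some set fails is thus less than $(n^6/q)^K<1$. ∎

In particular, a node with count at least $2K$ can decode, whatever the adversary has done.

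### B. Labels and sweeps

**Lemma 2.** *Suppose that in some round the nodes have labels from a totally ordered set, with "no label" treated as the worst value. If $r$ distinct values occur, there are at least $r-1$ pairs $(v,\lambda)$ such that $v$ has a neighbor whose label $\lambda$ is better than that of $v$.*

*Proof.* Identify nodes with equal labels. The resulting graph is connected and has $r$ vertices, so it has at least $r-1$ edges. An edge joining $\lambda$ to a worse value $\lambda'$ gives such a pair, with $v$ labeled $\lambda'$. The pair determines the edge. ∎

In a sweep, a *delivery* is a triple consisting of a round, a node, and an item, such that the node does not hold the item and hears it transmitted. An item is *light* if some node holds it at the start of the sweep and holds at most $P/2$ items at the end. In all our sweeps, a node never ceases to hold an item.

**Lemma 3.** *If at least a fraction $\varphi\ge 2/\Lambda$ of the items are light, the sweep makes at least $T(\varphi\Lambda/2-1)$ deliveries.*

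*Proof.* Each item lies on $P$ lines, and two distinct items share at most one line. Take a light item and a node witnessing that it is light. On at least $P/2$ of the lines through the item, this node holds no other item, even at the end of the sweep. The item is its label in every round spent on those lines.

Put $\tau=\lceil T/P^2\rceil$. The number of distinct labels, summed over the $\tau P^2$ rounds, is at least $\varphi\Lambda P\cdot(P/2)\cdot\tau$. A node holds no item on the current line that is better than its label, so every pair supplied by Lemma 2 is a delivery. There are therefore at least $\tau P^2(\varphi\Lambda/2-1)$ deliveries. ∎

In the spread stage and in draining, distinct deliveries are distinct innovative receptions.

### C. Proof of Theorem 1

**Running time.** Stages 1, 2, and 5 take $O(Rn)$ rounds. Stage 3 takes $R^3p\cdot Ry\le 8Rn$ rounds. Stage 4 takes at most $R(n+p^2)\le17Rn$ rounds, since $p^2\le16R^{26}\le16n$.

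An epoch has at most $2R^2M\le4R^{10}$ steps, so it takes $O(R^{11}n)$ rounds, including draining. The whole scheme takes $O(R^{21}n)=O(nK/R)$ rounds, which is at most $n^2$. An epoch uses at most $RM+1\le3R^9$ blocks, so $O(R^{19})\le n$ blocks are used in all. All headers are therefore within the ranges of Section II-A.

**Tests.** A bit of the OR is 1 with probability at least $1-1/e$ if $|Z|\ge y$, and at most $1/2$ if $|Z|\le y/2$. Say that a test *errs* if it fails in the first case or passes in the second. The tested set is determined before the bits are drawn. By Hoeffding's inequality, a test errs with probability at most $n^{-2}$. There are $O(R^{21})\le n$ tests, so with probability at least $1-1/n$ none errs. We assume this from now on.

**Gain.** The *gain* of an epoch is the total increase in the counts of the nodes that were not sources at its start. In any round, at most $R^3$ distinct packets of one block are transmitted. A node thus has at most $x-1+R^3\le2x$ innovative receptions from a block that it completes. For a block that it does not complete, each innovative reception raises its count by one. Hence

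$$\text{gain}\ \ge\ \tfrac12\,(\text{number of innovative receptions in the epoch}).\tag{1}$$

**Lemma 4.** *Suppose that a step ends at stage 2, or that it has at least $Ry$ downstream nodes and moves no block. Then it contains at least $R^2n/4$ innovative receptions.*

*Proof.* During the merge stage, a node can come to hold a new block only by receiving one of its packets. That block must already be leading at some node. The set of leading blocks therefore only shrinks during this stage.

If the step ends at stage 2, at least $R+1$ blocks were leading in every round of the merge stage. Apply Lemma 2 with leading blocks as labels. Each resulting pair is a node that receives the fresh packet of a block it does not hold. This gives at least $R\cdot Rn$ innovative receptions.

In the other case, no test passes, so $|Z_B|<y$ for every candidate $B$. In each phase of stage 3, the set of upstream nodes and adopters grows in every round until it contains all nodes. At least $Ry$ downstream nodes therefore adopt a packet. There are at most $R$ candidates, so some candidate's packet is adopted by at least $y$ nodes. Some one candidate $B$ has this property in at least a fraction $1/R$ of the phases.

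For each such phase, one of these adopters lies outside $Z_B$. It has fewer than $x\le p/2$ packets of $B$ even at the end of the step. The packet it adopted is thus light in the sweep for $B$. Lemma 3, with $\varphi=1/R$ and $\Lambda=R^3$, gives at least $n(R^2/2-1)\ge R^2n/4$ innovative receptions. ∎

When a block $B$ is moved, call $Z_B$ its set of *acceptors*. This set has more than $y/2$ members, none of which is a source. If $B$ is moved again, its acceptors are redefined.

**Lemma 5.** *Distinct blocks in the same queue $\ell\le R$ have disjoint sets of acceptors.*

*Proof.* Suppose that $B$ entered queue $\ell$ before $B'$. Blocks move only to lower queues, so $B$ was in queue $\ell$ throughout the step that moved $B'$. The acceptors of $B$ held $B$ throughout that step.

At stage 2 of that step, no leading block was in queue $\ell$. The leading block of each acceptor of $B$ was therefore in a higher queue, and all these nodes were upstream. The acceptors of $B'$ were downstream. ∎

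**Lemma 6.** *An epoch that starts with at least $n/R$ non-sources has gain at least $R^{12}n/16$.*

*Proof.* We distinguish three cases.

*Case 1: some step has fewer than $Ry$ downstream nodes.* Every upstream non-source has completed a block of this epoch. The gain is at least

$$x(n/R-Ry)\ \ge\ R^{12}n/2.$$

*Case 2: Case 1 does not hold, and no queue fills.* Blocks never leave the set of queues $1,\dots,R$ during an epoch, so fewer than $RM$ blocks enter it. Each moves at most $R$ times. Fewer than $R^2M$ of the $2R^2M$ steps therefore move a block.

At least $R^2M\ge R^{10}$ steps satisfy Lemma 4. By (1), the gain is at least $R^{12}n/8$.

*Case 3: some queue fills.* Suppose first that at least half of its $M$ blocks are light in the draining sweep. Lemma 3 gives at least

$$R^{11}n\,(R/4-1)\ \ge\ R^{12}n/8$$

innovative receptions, and (1) proves the claim.

Otherwise, more than $M/2$ of the blocks are not light. Every acceptor of such a block holds more than $p'/2$ blocks of this epoch when the sweep ends. By Lemma 5, there are at least $(M/2)(y/2)$ such nodes. The gain is at least

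$$\frac M2\cdot\frac y2\cdot\frac{p'}2\cdot x\ \ge\ \frac18\,R^{8}\cdot\frac{n}{R^{16}}\cdot R^{7}\cdot R^{13}\ =\ \frac{R^{12}n}{8}.\qquad∎$$

**Conclusion of the proof.** A non-source starts an epoch with count below $2K$, and its count rises by at most $3R^9x=3K$ during the epoch. The gains of all epochs therefore sum to at most $5Kn$.

By Lemma 6, at most $80R^{10}$ epochs start with $n/R$ or more non-sources. After $81R^{10}$ epochs, fewer than $n/R$ remain. Flooding each token for $\lceil n/R\rceil$ rounds reaches all of them. Decoding is always correct by Lemma 1, whether or not a test errs. ∎

### D. Proof of Theorem 2

Put $R=\lfloor k^{1/26}\rfloor$. If $R$ is below the constant required in Section II, then $k=O(1)$ and we elect the tokens one at a time. Otherwise, fix a prime $P\in[2K,4K]$ and put $L=RP$.

All tokens start *unfinished*. A token is declared finished only when every node knows it. Nodes store every token they hear, and they repeat the following iteration.

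1. An elected node chooses $a\in\mathbb F_q\setminus\{0\}$ and $b\in\mathbb F_q$ uniformly and floods them. These define the hash function $h(z)=((az+b)\bmod q)\bmod L$.
2. The nodes run a sweep on the $L$ hash values, with prime $P$, width $R$, and duration $12nK/R$. A node holds an item if it has an unfinished token with that hash value. It transmits the item by broadcasting such a token.
3. If some node has at least $K$ unfinished tokens, one such node is elected and sends $K$ of them by Theorem 1. A further election checks whether every node has learned them. If so, they are declared finished.
4. Up to $K/R$ further unfinished tokens are elected one at a time and declared finished. The algorithm stops when an election finds none.

The algorithm always terminates correctly, by part 4. Since $P^2\le16R^{44}\le16nR^{18}$, an iteration takes $O(nK/R)$ rounds.

Suppose that at least $L$ tokens are unfinished at the start of an iteration, and fix $L$ of them. Two distinct tokens collide under $h$ with probability at most $1/L$ [9]. With probability at least $1/2$, there are thus at most $L$ colliding pairs among the fixed tokens. On this event, the squares of the multiplicities of their hash values sum to at most $3L$. By the Cauchy–Schwarz inequality, they take at least $L/3$ distinct hash values.

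Assume this event, and suppose that every node has fewer than $K\le P/2$ unfinished tokens after the sweep. Then at least a third of the items are light. Lemma 3 gives at least

$$\frac{12nK}{R}\Bigl(\frac R6-1\Bigr)\ \ge\ nK$$

deliveries. Each gives a node an unfinished token that it did not have, which contradicts the supposition.

Thus, given any past, an iteration that starts with at least $L$ unfinished tokens finishes $K$ of them in part 3 with probability at least $1/4$. At most $k/K=O(R^4)$ such successes can occur. Once fewer than $L\le4RK$ tokens remain, part 4 finishes them within $O(R^2)$ iterations.

The expected number of iterations is therefore $O(R^4)$, and the expected time is

$$O(R^4\cdot nK/R)=O(nR^{25})=O(nk^{25/26}).$$

By a Chernoff bound, $O(R^4+\log n)$ iterations suffice with probability at least $1-1/n$. This is $O(R^4)$ when $k\ge\log^7n$. ∎

### E. Proof of Theorem 3

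We use doubling and verification, as in [2]. Let $\bar n$ be the known polynomial bound on $\nu$. Choose a prime $q>\bar n^6$ large enough to contain all identifiers, with $\log q=O(\log\nu)$.

The nodes try guesses $n=2,4,8,\dots$, capped at $\bar n$. For each guess, they run Theorem 2 with $k=n$ and their identifiers as tokens. They stop after eight times its expected-time bound. If $n<\nu$, this run may behave arbitrarily. Let $S_v$ be the set of finished tokens recorded by node $v$.

Node $v$ raises a flag if its own identifier is not in $S_v$, or if $|S_v|>n$. It also chooses a uniform $\xi_v\in\mathbb F_q$. For $n$ rounds, it broadcasts its flag, the point $\xi_v$, and the fingerprint

$$\prod_{z\in S_v}(\xi_v-z).$$

It raises its flag on hearing a flag, or a fingerprint that disagrees with its own set evaluated at the sender's point.

Two distinct sets of size at most $n$ agree at a uniform point with probability at most $n/q$. By a union bound over pairs of nodes, every comparison for this guess is correct except with probability $\bar n^{-3}$. This holds whichever topologies the adversary chooses.

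Assume that the comparisons are correct and that $v$ ends without a flag. The nodes whose information can reach $v$ during these $n$ rounds number at least $\min\{\nu,n+1\}$. All of them have the set $S_v$ and belong to it. Since $|S_v|\le n$, it follows that $\nu\le n$ and that $S_v$ contains every identifier.

When $\nu\le n$, the algorithm records no false tokens, so $|S_v|=\nu$. Moreover, all nodes then have the same set and none raises a flag. They all stop together and output $\nu$.

By Markov's inequality, each guess $n\ge\nu$ succeeds with probability at least $7/8$. Doubling the guess multiplies its cost by less than four, so the expected time is $O(\nu^{51/26})$. The expected number of guesses is $O(\log\nu)$, so the error probability is $O(1/\nu)$. ∎
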